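# Conformal vector fields are locally Möbius in every signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conformal vector field on a smooth pseudo-Riemannian manifold of dimension at least three is, near each of its zeros, smoothly conjugate to a conformal vector field of flat space. For analytic metrics the conjugacy is analytic. This answers a question of Frances and Melnick in all signatures. We also prove that the conformal curvature vanishes to infinite order at every non-linearizable zero of a conformal vector field, and at every non-linearizable fixed point of a conformal map.

## 1. Introduction

Throughout, $(M,g)$ is a connected smooth pseudo-Riemannian manifold of signature $(p,q)$ and dimension $n=p+q\ge3$. Let $X$ be a conformal vector field, so that $\mathcal L_Xg=\phi g$, and let $x_0$ be a zero of $X$. In geodesic normal coordinates, the second-order Taylor polynomial of $X$ at $x_0$ is

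$$X^{(2)}(y)=\nabla_yX+\tfrac12\,d\phi(y)\,y-\tfrac14\,g(y,y)\operatorname{grad}\phi,\qquad y\in T_{x_0}M;$$

see [D, §9]. This is a conformal field of the flat space $T_{x_0}M$, that is, a Möbius field. It is called the *holonomy field* of $X$ at $x_0$. Frances [F, Question 1.1] and Frances–Melnick [FM, Question 1.1] asked:

> Is a conformal vector field always locally conjugate, near a zero, to its holonomy field?

A positive answer reduces the local classification of conformal vector fields to explicit quadratic models.

### Previous results

* Derdzinski [D] showed, in every signature, that the zero set of $X$ is a totally umbilical submanifold apart from possible quadric singularities. The Riemannian case is due to Belgun, Moroianu and Ornea [BMO].
* Frances [F] answered the question positively for Riemannian metrics, and for linearizable fields in any signature.
* Frances and Melnick [FM] answered it for *analytic Lorentzian* metrics. They also answered it for analytic metrics of any signature when $\nabla X$ is *semisimple* at $x_0$. In both cases they showed that $X$ is linearizable or $g$ is conformally flat.
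* For smooth indefinite metrics, curvature vanishing is known for special kinds of zeros. For example, suppose $X$ is not linearizable and the differential of its flow at $x_0$ is bounded. Then $x_0$ lies in the closure of a conformally flat open set [FM]. See also [CM, MN].

The recent paper [DFMPZ] uses [FM] to prove a local analytic version of the Lorentzian Lichnerowicz conjecture. It notes in §2.2 that no classification of local normal forms is available in the smooth setting.

### New results

**Theorem A.** *In every signature, a conformal vector field is $C^\infty$-conjugate to $X^{(2)}$ near each of its zeros. If $g$ is real-analytic, the conjugacy can be chosen real-analytic.*

**Theorem B.** *Let $X$ be a conformal vector field vanishing at $x_0$, or let $f$ be a local conformal diffeomorphism fixing $x_0$.*

1. *If $X$ (respectively $f$) is not smoothly linearizable at $x_0$, then the Weyl and Cotton tensors vanish to infinite order at $x_0$. For $X$, they also vanish to infinite order at all nearby zeros.*
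2. *If $g$ is real-analytic, then either $X$ (respectively $f$) is analytically linearizable at $x_0$, or $(M,g)$ is conformally flat.*

**Corollary C.** *Suppose that the Weyl and Cotton tensors do not both vanish to infinite order at a zero $x_0$ of $X$. Then, near $x_0$, the field $X$ is homothetic for a metric conformal to $g$, and its zero set is a smooth totally umbilical submanifold. In particular, for analytic metrics the singularities in Derdzinski's theorem occur only in the conformally flat case.*

The smooth case of Theorem A cannot be reduced to conformal flatness of a neighborhood, as was already noted in [FM]. Here is a simple example. Put $F(u)=u^{-5}e^{-1/u}$ for $u>0$ and $F(u)=0$ otherwise, and let

$$g=2\,du\,dv+dx^2+x^3F(u)\,du^2,\qquad X=u^2\partial_u+(u-1)x\,\partial_x-(2v+\tfrac12x^2)\,\partial_v .$$

Then $\mathcal L_Xg=2(u-1)g$. The origin is an isolated zero with singular linear part, so $X$ is not linearizable. The Cotton tensor is nonzero wherever $u>0$.

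### Method

We transport the curvature and all its derivatives to the flat model along short paths. The unipotent part of the holonomy acts polynomially on the resulting tensors, so boundedness forces invariance. A nonzero tensor of this kind, however, determines its base point. This proves that the curvature vanishes to infinite order along a semialgebraic set of trapped orbits (§3).

We then construct a chart that is conformal to infinite order along this set (§4). The remaining error is removed by a Sternberg-type argument that requires only polynomial rates (§§5–6).

The comparison of short paths with their developments comes from [F, FM]. Polynomial behavior of invariant tensors along special curves was used in [MN] for zeros with trivial linear part. Section 5 adapts Nelson's wave-operator proof of Sternberg's theorem [N].

We write $F\equiv_AF'$ if $F$ and $F'$ have the same infinite jet at every point of $A$ in their common domain. The letters $c$ and $\alpha$ denote positive constants that may change from line to line.

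## 2. The Cartan connection and the holonomy

### The model

Let $V=\mathbb Re_0\oplus E\oplus\mathbb Re_\infty$ carry a form of signature $(p+1,q+1)$. Here $e_0,e_\infty$ are null, $\langle e_0,e_\infty\rangle=1$, and $E$ is their orthogonal complement. Let $Q$ be the compact manifold of null rays in $V$, and put $o=[e_0]$.

Let $G=O(V)$, let $P$ be the stabilizer of $o$, and let $G_0\subset P$ be the subgroup that also fixes $[e_\infty]$. For $Z\in\mathfrak g$, write $Z_Q$ for the induced vector field on $Q$.

In the usual grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, identify the abelian algebra $\mathfrak g_{-1}$ with $E$. Then $\tau_y=\exp y$ satisfies
$$\tau_ye_0=e_0+y-\tfrac12\langle y,y\rangle e_\infty .$$
We regard $E$ as an open subset of $Q$ through $y\mapsto\tau_yo$, so that $0=o$. The group $G_0$ acts linearly in this chart.

### Curvature

The conformal class of $g$ determines a principal $P$-bundle $\pi:\mathcal G\to M$ with a normal Cartan connection $\omega$ [K, Ch. IV; CS, §1.6]. Both are analytic when $g$ is. Conformal maps and fields lift to $\mathcal G$ and preserve $\omega$. We denote the lifts by the same letters.

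For $Z\in\mathfrak g$, put $\hat Z=\omega^{-1}(Z)$, and let $\varphi_Z$ be its time-one flow. Let $\Omega=d\omega+\frac12[\omega,\omega]$, and let $\kappa(b)(Z,Z')=\Omega_b(\hat Z,\hat Z')$. This vanishes when $Z\in\mathfrak p$. Define
$$\kappa_j:\mathcal G\to W^j:=(\mathfrak g^*)^{\otimes j}\otimes\Lambda^2\mathfrak g^*\otimes\mathfrak g,\qquad \kappa_j(Z_1,\dots,Z_j)=\hat Z_1\cdots\hat Z_j\,\kappa .$$
These functions satisfy $\kappa_j(bp)=p^{-1}\kappa_j(b)$ for $p\in P$. Note that $W^j$ is a representation of the whole group $G$.

Let $\mathcal F\subset\mathcal G$ be the common zero set of all the $\kappa_j$. It is the closed $P$-invariant set where $\kappa$ vanishes to infinite order. The Weyl and Cotton tensors are the components of $\kappa$ in the splitting defined by $g$, so they vanish to infinite order on $\pi(\mathcal F)$.

### Holonomy

Fix $b_0$ over $x_0$. The holonomy of $f$ is the element $h\in P$ with $f(b_0)=b_0h$. The holonomy of $X$ is $Y=\omega_{b_0}(X)\in\mathfrak p$. Changing $b_0$ conjugates $h$ and $Y$ by an element of $P$.

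The bundle $\mathcal G$ is a bundle of second-order frames [K, Ch. IV]. If $b_0$ is the 2-jet of a geodesic normal chart, then $X$ and $Y_Q$ have the same 2-jet in that chart. Since $Y_Q$ is quadratic on $E$, it equals $X^{(2)}$. To prove Theorem A, it therefore suffices to conjugate $X$ to $Y_Q$ for any one choice of $b_0$.

When studying $X$, we let $f$ be its time-one map, so that $h=e^Y$. Write the real Jordan decompositions as
$$h=k\,e^Se^N,\qquad Y=T+S+N.$$
The factors commute, $k$ and $T$ are elliptic, $S$ is real-diagonalizable, and $N$ is nilpotent.

Let $\mathbb T$ be the closure of the group generated by $k$, or of $e^{\mathbb RT}$ in the case of a field. It is compact and fixes $e_0$. Also $Ne_0=0$, and $Se_0=ae_0$ for some $a\in\mathbb R$. Write $V_\mu=\ker(S-\mu)$. Then $V_\mu\perp V_{\mu'}$ unless $\mu+\mu'=0$.

**Lemma 2.1.** *One can choose $b_0$ so that $\mathbb T\subset G_0$ and $S\in\mathfrak g_0$. If $e_0\notin NV$, one can also arrange that $N\in\mathfrak g_0$. In that case the chart $y\mapsto\pi\varphi_y(b_0)$ conjugates the linear map $h$ to $f$, and the linear field $Y_Q$ to $X$.*

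*Proof* (compare [F, Proposition 4.2]). Choose $w\in V_{-a}$ with $\langle w,e_0\rangle=1$. If $e_0\notin NV=(\ker N)^\perp$, choose it in $\ker N$.

Average $w$ over $\mathbb T$, and then subtract $\frac12\langle w,w\rangle e_0$. The latter term vanishes unless $a=0$, so all the stated properties persist and $w$ becomes null. After conjugation in $P$ we may assume $[w]=[e_\infty]$. This proves the first two assertions.

For $h\in G_0$ we have $f(\varphi_yb_0)=\varphi_y(b_0h)=(\varphi_{\operatorname{Ad}_hy}b_0)h$. The same identity applies to every time of the flow of $X$. ∎

The chart in Lemma 2.1 is analytic when $g$ is. Thus Theorems A and B hold if $e_0\notin NV$. From now on, $b_0$ is chosen as in the lemma, and we assume
$$e_0\in NV,\quad\text{equivalently}\quad e_0\in NV_a.\tag{2.1}$$

Let $C\subset Q$ be the set of null rays in $V_a$. It is a compact submanifold, because $V_a$ is totally isotropic when $a\ne0$ and nondegenerate when $a=0$. It is preserved by the centralizer of $S$ and fixed pointwise by $e^{tS}$. Its intersection with $E$ is the linear subspace $E_0=E\cap V_a$.

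Choose a $\mathbb T$-invariant Euclidean norm on $E$, with open balls $\mathbb B_r$ about $0$. Define the *trapped set*
$$\Lambda_r=\{y\in C:\ e^{tN}y\in\overline{\mathbb B}_r\text{ for all }t\in\mathbb R\}.$$
It is compact, contains $o$, and is invariant under $\mathbb T$, $e^{tS}$ and $e^{tN}$.

## 3. Vanishing of the curvature

For $y\in Q$, let $\mathfrak p_y$ be its stabilizer algebra. Let $W_y^j\subset W^j$ consist of the tensors that vanish whenever one of their two skew arguments lies in $\mathfrak p_y$. Then $uW^j_y=W^j_{uy}$ for $u\in G$, and $\kappa_j$ takes values in $W_o^j$.

**Lemma 3.1.** *If $y=[v]$ and $y'=[v']$ with $v,v'$ linearly independent, then $W^j_y\cap W^j_{y'}=0$.*

*Proof.* Identify $\mathfrak g$ with $\Lambda^2V$. The orthogonal complement of $\mathfrak p_y$ for the trace form is $v\wedge v^\perp$. A bivector divisible by both $v$ and $v'$ is a multiple of $v\wedge v'$. Hence $\mathfrak p_y+\mathfrak p_{y'}$ has codimension at most one in $\mathfrak g$. An alternating bilinear map whose kernel contains a hyperplane is zero. ∎

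A *path* will be an absolutely continuous map $\gamma:[0,1]\to E$ with $\gamma(0)=0$. Its *lift* $\beta_\gamma$ solves
$$\omega(\dot\beta_\gamma)=\dot\gamma,\qquad\beta_\gamma(0)=b_0 .$$
Fix a small relatively compact coordinate ball $\mathcal N$ about $b_0$, on which $f$ is defined. Choose $\ell>0$ so that all paths of length at most $3\ell$ have lifts contained in $\mathcal N$. Call such paths *short*. For a short path, put
$$K_j(\gamma)=\tau_{\gamma(1)}\,\kappa_j(\beta_\gamma(1))\in W^j_{\gamma(1)} .$$
For each $j$, these tensors form a bounded set.

**Lemma 3.2.** *If $\gamma$ and $h\gamma$ are short paths, then $K_j(h\gamma)=hK_j(\gamma)$.*

*Proof.* Write $h\tau_{\gamma(s)}=\tau_{h\gamma(s)}\,p(s)$, with $p(s)\in P$ and $p(0)=h$. The curve $f(\beta_\gamma)p^{-1}$ starts at $b_0$. Its $\omega$-derivative is $\operatorname{Ad}_p\dot\gamma-\dot pp^{-1}$, which is also the Maurer–Cartan derivative of $h\tau_\gamma p^{-1}=\tau_{h\gamma}$. This curve is therefore $\beta_{h\gamma}$. Since $\kappa_j\circ f=\kappa_j$,
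$$K_j(h\gamma)=\tau_{h\gamma(1)}\,p(1)\,\kappa_j(\beta_\gamma(1))=hK_j(\gamma).\qquad∎$$

For $K\in W^j$, write $K=\sum K^\mu$ for its decomposition into eigenvectors of $S$.

**Lemma 3.3.** *Let $\gamma$ end at a point $y\in C$ with $e^Ny\neq y$. If $h^m\gamma$ is short for all integers $m\ge0$, then $K_j(\gamma)^\mu=0$ for all $\mu\ge0$. If it is short for all $m\le0$, the same holds for all $\mu\le0$.*

*Proof.* We treat $m\geq 0$; the other case is symmetric. Put $K=K_j(\gamma)$. By Lemma 3.2, $h^mK$ is bounded. Since $\mathbb T$ is compact, each sequence $e^{m\mu}e^{mN}K^\mu$ is bounded.

Now $e^{mN}K^\mu$ is a polynomial in $m$. It must therefore vanish if $\mu>0$, and be constant if $\mu=0$.

The group $e^{tS}$ fixes $y$, so it preserves $W_y^j$. Hence $K^0\in W^j_y$. Also $K^0=e^NK^0\in W^j_{e^Ny}$. Since $e^N$ is unipotent, the distinct rays $y$ and $e^Ny$ span distinct lines. Lemma 3.1 gives $K^0=0$. ∎

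The next lemma lets us treat fixed points of $e^N$ as well. This is where (2.1) is used.

**Lemma 3.4.** *Let $y\in\Lambda_r$ be fixed by $e^N$. There is a smooth arc $\eta$ in $C\cap E$ with $\eta(0)=y$ such that, for all small $\varepsilon\ne0$:*

* *$e^N\eta(\varepsilon)\ne\eta(\varepsilon)$;*
* *whenever $t\varepsilon\ge0$, the image under $e^{tN}$ of the part of $\eta$ between $0$ and $\varepsilon$ lies in $E$ and has length at most $2r$.*

*Proof.* Put $v=\tau_ye_0$. Then $v\in V_a$ and $Nv=0$. We construct null vectors $v_\varepsilon\in V_a$ with $v_0=v$ and $Nv_\varepsilon\ne0$ for $\varepsilon\ne0$, and set $\eta(\varepsilon)=[v_\varepsilon]$.

*Case 1: $a\ne0$, or $a=0$ and $v\notin NV_0$.* By (2.1), there is $w\in V_a$ with $Nw=e_0$. If $a\neq0$, take $v_\varepsilon=v+\varepsilon w$. If $a=0$, choose $z\in V_0\cap\ker N$ with $\langle v,z\rangle\ne0$. The implicit function theorem then gives null vectors $v_\varepsilon=v+\varepsilon w+s(\varepsilon)z$ with $s(0)=0$.

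In both situations $e^{tN}v_\varepsilon=v_\varepsilon+t\varepsilon e_0$. In the chart $E$ this reads
$$e^{tN}\eta(\varepsilon)=\frac{\eta(\varepsilon)}{1+t\varepsilon/\langle v_\varepsilon,e_\infty\rangle}.$$
For small $\varepsilon$ with $t\varepsilon\ge0$, the scalar factor is monotone in $\varepsilon$ and lies in $(0,1]$. The length in question is thus at most the length of the arc of $\eta$ plus the maximum of $|\eta|$ on it. This is at most $2r$ for small $\varepsilon$.

*Case 2: $a=0$ and $v\in NV_0$.* Write $v=N^mw$, with $w\in V_0$ and $m\ge1$ maximal. Since $v\notin N^{m+1}V_0$, there is $z\in V_0\cap\ker N^{m+1}$ with $\langle v,z\rangle\ne0$.

The vector $N^mz$ is null, lies in $\ker N$, and is not orthogonal to $w$. Adding a multiple of it to $w$, we may assume that $w$ is null. Put
$$v_\varepsilon=m!\,\varepsilon^me^{N/\varepsilon}w .$$
This is polynomial in $\varepsilon$ and has the required properties. For $t\varepsilon\ge0$ we have $e^{tN}\eta(\varepsilon)=\eta(\varepsilon/(1+t\varepsilon))$. So $e^{tN}$ maps the arc onto a subarc, which gives the length bound. ∎

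Assume $2r\le\ell$. Call a path $\gamma$ in $\Lambda_r$ *admissible* if $e^{tN}\gamma$ has length at most $\ell$ for every $t\in\mathbb R$.

**Proposition 3.5.** *The lift of every admissible path lies in $\mathcal F$.*

*Proof.* Initial segments of admissible paths are admissible, so it suffices to prove $K_j(\gamma)=0$ for all $j$. On $C$ we have $h^m=k^me^{mN}$, and $k$ preserves lengths. Hence every $h^m\gamma$ is short.

If $e^N$ does not fix $y=\gamma(1)$, Lemma 3.3 applies in both time directions and gives the result.

Otherwise, let $\gamma_\varepsilon$ be $\gamma$ followed by the arc from $y$ to $\eta(\varepsilon)$ given by Lemma 3.4. Then $h^m\gamma_\varepsilon$ is short whenever $m\varepsilon\ge0$. By Lemma 3.3, $K_j(\gamma_\varepsilon)^\mu=0$ whenever $\mu\varepsilon\ge0$. Let $\varepsilon$ tend to $0$ from each side. All components of $K_j(\gamma)$ then vanish. ∎

The constant path is admissible, so $b_0\in\mathcal F$. This proves Theorem B(1) at $x_0$.

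If $g$ is analytic, it follows that $\kappa=0$, so $g$ is conformally flat. This proves Theorem B(2). In that case a local developing map is analytic and conjugates $X$ to $Y_Q$, which proves the analytic part of Theorem A.

The rest of the paper concerns a conformal vector field of a smooth metric.

## 4. A chart adapted to the trapped set

We use the following standard facts about semialgebraic sets [BCR, Chapters 2 and 9].

* A semialgebraic family of pairs of sets, parametrized by $r>0$, is semialgebraically trivial over some interval $(0,r_1]$ (Hardt's theorem).
* A closed semialgebraic set is locally semialgebraically homeomorphic to a cone.
* In a semialgebraic family of functions of one variable, the number of intervals needed to make each function $C^1$ and monotone is uniformly bounded.
* On a compact semialgebraic set, the distance to the nonempty zero set of a continuous semialgebraic function $F$ is at most $c|F|^\alpha$ (Łojasiewicz's inequality). Continuous semialgebraic maps on such a set are Hölder continuous.
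* A semialgebraic function of $t$ that tends to zero as $t\to+\infty$ is $O(t^{-\alpha})$.

**Lemma 4.1.** *For some $r\in(0,\ell/2]$, there are a compact neighborhood $A$ of $0$ in $\Lambda_r$ and admissible paths $\gamma_y$ from $0$ to $y$, for $y\in A$, such that $\gamma_0$ is constant and*
$$\sup_s|\gamma_y(s)-\gamma_{y'}(s)|\le c\,|y-y'|^\alpha .$$

*Proof.* The sets $\Lambda_r$ form a semialgebraic family, since $e^{tN}$ is polynomial in $t$. Hardt's theorem gives a semialgebraic family of homeomorphisms $\theta_r:\Lambda_{r_1}\to\Lambda_r$ fixing $0$, for $0<r\le r_1$.

The conic structure gives a compact semialgebraic neighborhood $A_1$ of $0$ in $\Lambda_{r_1}$ and a continuous semialgebraic map $\Gamma:[0,1]\times A_1\to A_1$ with
$$\Gamma(0,z)=\Gamma(s,0)=0,\qquad\Gamma(1,z)=z.$$

The paths $s\mapsto e^{tN}\theta_r\Gamma(s,z)$ form a semialgebraic family and lie in $\overline{\mathbb B}_r$. Each coordinate is continuous and piecewise $C^1$ and monotone. The number of pieces is at most some $m$ independent of $(t,r,z)$. Hence these paths are absolutely continuous, of length at most $2nmr$.

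Choose $r$ with $2nmr\le\ell$. Put $A=\theta_rA_1$ and $\gamma_y(s)=\theta_r\Gamma(s,\theta_r^{-1}y)$. The map $(s,y)\mapsto\gamma_y(s)$ is continuous and semialgebraic on a compact set, so it is Hölder continuous. ∎

Fix this $r$, and write $\Lambda=\Lambda_r$. Put $b(y)=\beta_{\gamma_y}(1)$ for $y\in A$. By Proposition 3.5, $b(y)\in\mathcal F$.

**Proposition 4.2.** *There is a smooth map $\sigma$ from a neighborhood of $0$ in $E$ to $\mathcal G$ such that $\sigma(y)=b(y)$ for $y\in\Lambda$ near $0$, and $\sigma^*\omega\equiv_\Lambda dy$.*

*Proof.* We use the coordinates on $\mathcal N$. The estimates below hold for every $m$, with constants depending on $m$.

Let $b\in\mathcal F$ lie on the lift of an admissible path, and let $z,u\in E$ with $z$ small. We have $\omega([\hat z,\hat u])=-\kappa(z,u)$, and $\kappa(\varphi_{sz}b)=O(|z|^m)$ for $0\le s\le1$, uniformly in $b$. Integrating the identity $\frac d{ds}\varphi_{sz}^*\hat u=\varphi_{sz}^*[\hat z,\hat u]$ gives
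$$d\varphi_{(1-s)z}\bigl(\hat u(\varphi_{sz}b)\bigr)=\hat u(\varphi_zb)+O(|z|^m|u|).\tag{4.1}$$
By variation of constants, the integral of the left side over $0\le s\le1$ is the derivative of $z\mapsto\varphi_zb$ in the direction $u$. Thus
$$\partial_u(\varphi_zb)=\hat u(\varphi_zb)+O(|z|^m|u|).\tag{4.2}$$

For $y\in A$, define $\sigma_y(z)=\varphi_{z-y}\,b(y)$ for $z$ near $y$. These maps are uniformly bounded in each $C^j$ norm. By (4.2), $\sigma_y^*\omega-dz$ vanishes to infinite order at $z=y$. We show that their jets are compatible.

Let $y,y'\in A$, with $d=|y-y'|$ small, and let $|z-y|\le d$. Let $\gamma$ be $\gamma_y$ followed by a constant path. Let $\gamma'$ be $\gamma_{y'}$ followed by the segment from $y'$ to $z$. Both are short, and $\sup|\gamma'-\gamma|\le cd^\alpha$.

Since $\beta_\gamma$ lies in $\mathcal F$, equation (4.1) at $s=0$ and equation (4.2) show that the curve $\tilde\beta=\varphi_{\gamma'-\gamma}(\beta_\gamma)$ satisfies
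$$\omega(\dot{\tilde\beta})=\dot\gamma'+O(d^m)\,(|\dot\gamma|+|\dot\gamma'|).$$
This curve starts at $b_0$ and ends at $\sigma_y(z)$. The lift of $\gamma'$ ends at $\sigma_{y'}(z)$. Gronwall's inequality gives
$$|\sigma_y(z)-\sigma_{y'}(z)|=O(d^m)\qquad\text{for }|z-y|\le d .$$

The Taylor polynomial of degree $m-1$ of $\sigma_y-\sigma_{y'}$ at $y$ is therefore $O(d^m)$ on this ball. Its coefficients of degree $j$ are thus $O(d^{m-j})$. As $m$ is arbitrary, every derivative of $\sigma_y-\sigma_{y'}$ at $y$ is $O(d^m)$ for all $m$.

Together with Taylor's formula for $\sigma_{y'}$, this shows that the jets $j^\infty_y\sigma_y$, for $y\in A$, satisfy Whitney's compatibility conditions. Whitney's extension theorem [W] gives a smooth map $\sigma$ with these jets. ∎

The map $\pi\sigma$ is a local diffeomorphism at $0$. We use it to regard $X$ as a vector field near $o$ in $Q$.

**Proposition 4.3.** *There are smooth $\mathfrak g$-valued functions $H$ and $\xi$ near $o$ such that*
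$$X(y)=H(y)_Q(y),\qquad H\equiv_\Lambda Y,\tag{4.3}$$
$$X\xi=[H,\xi],\qquad \xi\equiv_\Lambda Y .\tag{4.4}$$

*Proof.* Define a $G$-valued map $\delta$ on the local Cartan bundle by $\delta(\sigma(y)p)=\tau_yp$. By Proposition 4.2, the form $\delta^{-1}d\delta-\omega$ vanishes to infinite order over $\Lambda$. The functions
$$H=(X\delta)\delta^{-1},\qquad\xi=\operatorname{Ad}_\delta\bigl(\omega(X)\bigr)$$
are $P$-invariant, so they descend to the base. They satisfy $H\equiv_\Lambda\xi$. Differentiating the identity $\delta(b)o=\pi(b)$ gives $X(y)=H(y)_Q(y)$.

The equation $\mathcal L_X\omega=0$ reads
$$d(\omega(X))=[\omega(X),\omega]-\Omega(X,\cdot).\tag{4.5}$$
Consequently,
$$d\xi=\operatorname{Ad}_\delta\bigl([\delta^{-1}d\delta-\omega,\ \omega(X)]-\Omega(X,\cdot)\bigr).$$
This gives $X\xi=[H,\xi]$ and $d\xi\equiv_\Lambda0$.

Finally, $\Omega$ vanishes at every point of $\beta_{\gamma_y}$. By (4.5), $\operatorname{Ad}_{\tau_{\gamma_y(s)}}\omega(X)$ is constant along this lift. Hence $\xi(y)=Y$ for $y\in\Lambda$ near $o$. ∎

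## 5. Removing perturbations that vanish to infinite order

This section is independent of conformal geometry. Let $\psi_t$ be a smooth flow with generator $\zeta$ on a compact manifold $\Sigma$. Let $O\subset\Delta$ be nonempty compact invariant sets. Let $\lambda(t)$ be either $1+|t|$ or $e^{|t|}$.

A family indexed by $t$ is *tempered* if each of its $C^j$ norms is $O(\lambda(t)^m)$ for some $m=m(j)$. It is *rapidly decreasing* if each of these norms is $O(\lambda(t)^{-m})$ for every $m$. We assume the following.

**(H1)** The flow $\psi_t$ is tempered.

**(H2)** There are open neighborhoods $U,D,D'$ of $O$, with $\overline U\subset D$, such that for $t\ge0$
$$\psi_{[-t,t]}x\subset D\ \Longrightarrow\ \operatorname{dist}(x,\Delta)\le c\lambda(t)^{-\alpha},$$
$$\psi_{[0,t]}x\subset D'\ \Longrightarrow\ \operatorname{dist}(x,\Delta^+)\le c\lambda(t)^{-\alpha}.$$
Here $\Delta^+=\{x:\psi_{[0,\infty)}x\subset\overline U\}$.

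Let $L$ be a closed linear group, possibly trivial. A *skew field* is a right-$L$-invariant vector field on $\Sigma\times L$. Equivalently, it is a pair consisting of a vector field on $\Sigma$ and a function $\Sigma\to\mathfrak l$. Its flow consists of *skew maps* $(x,l)\mapsto(\varphi(x),u(x)l)$.

**Proposition 5.1.** *Assume (H1) and (H2).*

**(a)** *Suppose $\lambda(t)=1+|t|$. There is a neighborhood $U'$ of $O$ with the following property. Take any vector bundle over $\Sigma$ with a tempered linear lift of $\psi_t$, and put $\mathcal L=\frac d{dt}\big|_0\psi_t^*$. For every $\mu\in\mathbb R$ and every section $F\equiv_\Delta0$, the equation $(\mathcal L+\mu)w=F$ has a smooth solution $w\equiv_\Delta0$ on $U'$.*

**(b)** *Let $\mathcal Y=(\zeta,Y_0)$, where $Y_0\in\mathfrak l$ is constant and $e^{tY_0}$ grows at most polynomially in $|t|$. Let $\mathcal R\equiv_\Delta0$ be a skew field. Then, over a neighborhood of $O$, there is a skew diffeomorphism $\Phi\equiv_\Delta\mathrm{id}$ with $\Phi_*(\mathcal Y+\mathcal R)=\mathcal Y$.*

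*Proof.* **Cutoffs.** Choose an open neighborhood $U'$ of $O$ with $\overline{U'}\subset U\cap D'$.

Choose a smooth function $\rho\ge0$ that vanishes near $\overline U$, and whose time integral exceeds $1$ on every orbit segment meeting both $\overline U$ and $\Sigma\setminus D$. This is possible because the speed of the flow is bounded. Choose $\rho'$ in the same way for $(U',D')$.

Let $\theta$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $t\ge0$, put
$$\chi_t(x)=\theta\Bigl(\int_0^{2t}\rho(\psi_sx)\,ds\Bigr),\qquad\chi'_t(x)=\theta\Bigl(\int_0^t\rho'(\psi_{-s}x)\,ds\Bigr).$$
Both families are tempered. For sections of any bundle with a tempered lift, we claim:

1. If $F\equiv_\Delta0$, then $\chi_t\psi_t^*F$ is rapidly decreasing on $U$.
2. If $F\equiv_{\Delta^+}0$, then $F_t=\chi'_t\psi_{-t}^*F$ is rapidly decreasing on $U'$. On $U'$ it satisfies $F_0=F$ and $\partial_tF_t=-\mathcal LF_t$.

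For (1), let $x\in U\cap\operatorname{supp}\chi_t$. Then $\psi_{[0,2t]}x\subset D$, so $\psi_tx$ is within $c\lambda(t)^{-\alpha}$ of $\Delta$. Every derivative of $F$ at $\psi_tx$ is therefore $O(\lambda(t)^{-m})$ for all $m$. The chain and product rules introduce only tempered factors.

The decay in (2) follows in the same way, by applying the second part of (H2) to $\psi_{-t}x$. The differential equation holds because $\rho'=0$ on $U'$, which gives $(\partial_t+\zeta)\chi'_t=0$ there.

Since $\Delta$ is invariant, both operations also preserve vanishing to infinite order along $\Delta$.

**Proof of (a).** If $\mu<0$, take $w=-\int_0^\infty e^{\mu t}\psi_t^*F\,dt$. If $\mu>0$, take $w=\int_{-\infty}^0e^{\mu t}\psi_t^*F\,dt$.

Suppose $\mu=0$. By (1), the section
$$w_1=-\int_0^\infty\chi_t\psi_t^*F\,dt$$
is smooth on $U$. If $x\in\Delta^+\cap U$, then each $\chi_t$ equals $1$ near $x$. Taking jets at $x$ under the integral shows that $\mathcal Lw_1$ and $F$ have the same infinite jet at $x$.

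Multiply $F-\mathcal Lw_1$ by a cutoff supported in $U$ and equal to $1$ on $U'$. The result $F'$ vanishes to infinite order along $\Delta\cup\Delta^+$. By (2),
$$w=w_1+\int_0^\infty\chi'_t\psi_{-t}^*F'\,dt$$
solves the equation on $U'$.

**Proof of (b).** The flow of $\mathcal Y$ acts on skew fields by a tempered lift. We again write $\psi_t^*$ for this action, so that $\mathcal L=[\mathcal Y,\cdot]$.

We first record a consequence of Gronwall's inequality. Let $Z_t\equiv_\Delta0$ be a rapidly decreasing family of skew fields near $O$. Its time-dependent flow $\Phi_t$ exists for all $t\ge0$ over a fixed neighborhood of $O$, because $Z_t$ vanishes on $O$ and its $C^1$ norm is integrable in $t$. All higher norms are integrable too, so $\Phi_t$ converges in $C^\infty$ to a skew map $\Phi_\infty\equiv_\Delta\mathrm{id}$. This limit is a diffeomorphism over a neighborhood of $O$. The base trajectory $x_t$ of a point $x$ satisfies, for every $m$,
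$$\operatorname{dist}(x_t,x_\infty)\le c_m\,\lambda(t)^{-m}\operatorname{dist}(x,O).\tag{5.1}$$

First take $Z_t=\chi_t\psi_t^*\mathcal R$. Suppose that $x_\infty\in\Delta^+$. By (H1) and (5.1),
$$\operatorname{dist}(\psi_sx_t,\psi_sx_\infty)\le c\operatorname{dist}(x,O)\qquad(0\le s\le2t),$$
with $c$ independent of $t$. The points $\psi_sx_\infty$ lie in $\overline U$, and $\rho$ vanishes near $\overline U$. So if $x$ is close enough to $O$, then $\chi=1$ near every point $(t,x_t)$.

Near these points we have $\partial_tZ_t=[\mathcal Y,Z_t]$. Hence, as germs over $x$,
$$\frac d{dt}\Phi_t^*(\mathcal Y+Z_t)=\Phi_t^*\bigl([Z_t,\mathcal Y]+\partial_tZ_t\bigr)=0 .$$
Letting $t\to\infty$, we find that $\Phi_\infty^*\mathcal Y$ and $\mathcal Y+\mathcal R$ have the same infinite jet over $x$. Thus
$$\mathcal R'=(\Phi_\infty)_*(\mathcal Y+\mathcal R)-\mathcal Y$$
vanishes to infinite order along $\Delta\cup\Delta^+$ near $O$. Multiplying it by a cutoff equal to $1$ near $O$, we may assume that this holds globally.

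Now put $Z'_t=\chi'_t\psi_{-t}^*\mathcal R'$, and let $\Phi'_t$ be the flow of $-Z'_t$. By (2), over a fixed neighborhood of $O$,
$$\frac d{dt}(\Phi'_t)^*(\mathcal Y+Z'_t)=(\Phi'_t)^*\bigl([\mathcal Y,Z'_t]+\partial_tZ'_t\bigr)=0 .$$
Therefore $(\Phi'_\infty)^*\mathcal Y=\mathcal Y+\mathcal R'$. Take $\Phi=\Phi'_\infty\circ\Phi_\infty$. ∎

We apply the proposition in two settings.

**Lemma 5.2.** *The flow $\psi_t=e^{tY}$ satisfies (H1) and (H2) in each of the following cases:*

* **(I)** $\Sigma=C$, $O=\{o\}$, $\Delta=\Lambda$, $\lambda(t)=1+|t|$;
* **(II)** $\Sigma=Q$, $O=\Delta=C$, $\lambda(t)=e^{|t|}$.

*Proof.* (I) On $C$, the flow is $e^{tT}e^{tN}$. The first factor stays in a compact group. On Euclidean unit vectors, the second acts by $v\mapsto e^{tN}v/|e^{tN}v|$. The matrices $e^{\pm tN}$ are polynomial in $t$, so (H1) holds.

Take $D=C\cap\mathbb B_r$ and $U=D'=C\cap\mathbb B_{r/2}$. These balls are $\mathbb T$-invariant, so the factor $e^{tT}$ can be ignored in (H2). The compact sets
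$$\{x\in C:\ e^{sN}x\in\overline{\mathbb B}_r\text{ for }|s|\le t\}$$
decrease to $\Lambda$. Their maximal distance from $\Lambda$ is a semialgebraic function of $t$ that tends to zero, so it is $O(t^{-\alpha})$. The same argument with $0\le s\le t$ and radius $r/2$ gives the second part of (H2).

(II) Every smooth flow on a compact manifold satisfies (H1) with exponential weight.

Write $v=v_-+v_a+v_+$ according as the eigenvalue of $S$ is less than, equal to, or greater than $a$. Put $D_\varepsilon=\{[v]\in Q:|v_\pm|<\varepsilon|v_a|\}$. There are $c_0,\alpha_0>0$ such that, for $t\ge0$ and $v_a\neq0$,
$$\frac{|e^{\pm tY}v_\mp|}{|e^{\pm tY}v_a|}\le c_0\,e^{-\alpha_0t}\,\frac{|v_\mp|}{|v_a|}.$$
Take $D=D_1$, $U=D_{1/2}$ and $D'=D_\varepsilon$, where $\varepsilon<1$ and $4c_0\varepsilon<1$.

If $\psi_t[v]\in D$, then $|v_+|\le ce^{-\alpha_0t}|v|$. If $\psi_{-t}[v]\in D$, the same bound holds for $v_-$. Łojasiewicz's inequality gives the first part of (H2).

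It also shows that a point $x$ with $\psi_{[0,t]}x\subset D'$ is within $ce^{-\alpha t}$ of a point of $Q\cap\{v_+=0\}$. For large $t$, that point lies in $D_{2\varepsilon}$, and hence in $\Delta^+$. Bounded values of $t$ are absorbed in the constant. ∎

## 6. Proof of Theorem A in the smooth case

We start from (4.3) and work with germs at $o$. When applying Proposition 5.1, we first multiply the perturbation by a cutoff supported near $o$.

Suppose $u$ is a smooth $G$-valued function with $u\equiv_\Lambda1$. Then $y\mapsto u(y)y$ is a change of chart that agrees with the identity to infinite order along $\Lambda$. In the new chart, (4.3) holds with $H$ replaced by
$$H^u=(Xu)u^{-1}+uHu^{-1},$$
expressed in the new coordinates.

We write $w^*$ for the adjoint of $w\in\operatorname{End}V$ with respect to $\langle\,,\rangle$. For $w$ close to $1$, the element $w(w^*w)^{-1/2}$, defined by the binomial series, belongs to $G$.

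Let $L$ be the centralizer of $S$ in $G$. It preserves $C$.

**Step 1. We may assume that $H$ takes values in $\mathfrak l$.**

For each eigenvalue $\mu$ of $S$, let $\Pi_\mu(y)$ be the spectral projector of $\xi(y)$ for the eigenvalues whose real part is close to $\mu$. Let $\Pi^0_\mu$ be the corresponding projector of $Y$; its image is $V_\mu$. Near $Y$, these projectors depend smoothly on the matrix and are equivariant under conjugation. So (4.4) gives
$$X\Pi_\mu=[H,\Pi_\mu],\qquad\Pi_\mu\equiv_\Lambda\Pi^0_\mu .$$
Since $\xi$ is skew-adjoint, we also have $\Pi_\mu^*=\Pi_{-\mu}$.

Put $w=\sum_\mu\Pi^0_\mu\Pi_\mu$. Then $w\equiv_\Lambda1$ and $w\Pi_\mu=\Pi^0_\mu w$. Taking adjoints shows that $w^*w$ commutes with every $\Pi_\mu$. Hence $u=w(w^*w)^{-1/2}$ satisfies $u\Pi_\mu u^{-1}=\Pi^0_\mu$.

Differentiating this identity along $X$ gives $[H^u,\Pi^0_\mu]=0$. Thus $H^u$ takes values in $\mathfrak l$. In the new chart, $X$ is tangent to $C$.

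**Step 2. We may also assume that $H=Y$ on $C$.**

Apply Proposition 5.1(b) in setting (I) to the skew fields
$$\mathcal Y=(Y_Q|_C,\ Y-S),\qquad\mathcal Y+\mathcal R=(X|_C,\ H|_C-S).$$
This is allowed because $e^{t(Y-S)}=e^{t(T+N)}$ grows at most polynomially. We obtain an $L$-valued function $u\equiv_\Lambda1$ on $C$ near $o$ with
$$(Xu)u^{-1}+u(H-S)u^{-1}=Y-S .$$
As $u$ commutes with $S$, this says that $H^u=Y$ on $C$.

Choose a linear complement $E=E_0\oplus E_1$, and extend $u$ to be independent of the $E_1$ variable. The resulting change of chart preserves $C$, and $H^u$ still takes values in $\mathfrak l$.

**Step 3. We may assume that $H\equiv_CY$.**

For $\operatorname{End}V$-valued functions, define
$$\mathcal Dw=Xw-Yw+wH,\qquad\mathcal D_0w=Y_Qw-[Y,w].$$
Here $X$ and $Y_Q$ act by differentiation, and the other products are matrix products. For $G$-valued $u$ we have $H^u-Y=(\mathcal Du)u^{-1}$.

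Let $I^j$ denote the $\operatorname{End}V$-valued functions vanishing to order at least $j$ along $C$. By Steps 1 and 2, $X-Y_Q$ is a combination of fields tangent to $C$, with coefficients vanishing on $C$. Therefore
$$(\mathcal D-\mathcal D_0)I^j\subset I^{j+1},\qquad\mathcal D1=H-Y\in I^1.\tag{6.1}$$

The quotient $I^j/I^{j+1}$ is the space of sections of $\operatorname{Sym}^j\nu^*\otimes\operatorname{End}V$, where $\nu$ is the normal bundle of $C$. On this space, $\mathcal D_0$ generates the natural pull-back action of $e^{tY}$.

The group $e^{tS}$ acts on each fiber of this bundle. At $[v]\in C$, its action on $T_{[v]}Q\cong v^\perp/\mathbb Rv$ is induced by $e^{t(S-a)}$. The action on the fibers is thus diagonalizable, with real weights in a fixed finite set. So the bundle splits into smooth weight subbundles. On each of them $\mathcal D_0=\mathcal L+\mu$, where $\mu$ is a real constant and $\mathcal L$ generates the tempered action of $e^{t(T+N)}$.

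Proposition 5.1(a), in setting (I), therefore solves $\mathcal D_0w=F$ in $I^j/I^{j+1}$ whenever $F\equiv_\Lambda0$. The solution satisfies $w\equiv_\Lambda0$ and is defined on a neighborhood $U'$ that is independent of $j$.

Choose small radii $s_0>s_1>\cdots$ with a positive limit, and with $C\cap\mathbb B_{s_0}\subset U'$. Starting from $w_0=1$, we construct functions $w_j$ on $\mathbb B_{s_j}$ such that
$$w_j\equiv_\Lambda1,\qquad w_j-w_{j-1}\in I^j,\qquad\mathcal Dw_j\in I^{j+1}.$$
Given $w_{j-1}$, the class of $\mathcal Dw_{j-1}$ in $I^j/I^{j+1}$ vanishes to infinite order along $\Lambda$. Multiply it by a cutoff supported in $\mathbb B_{s_{j-1}}$ and equal to $1$ on $\mathbb B_{s_j}$, and solve the equation above. Represent the solution by a homogeneous polynomial of degree $j$ in the $E_1$ variable, with smooth coefficients in the $E_0$ variable. Subtract it from $w_{j-1}$. By (6.1), the result $w_j$ has the required properties.

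Borel's lemma with parameters now gives a smooth function $w$ near $o$ with
$$w|_C=1,\qquad w\equiv_\Lambda1,\qquad\mathcal Dw\equiv_C0 .$$
Since $H$ and $Y$ are skew-adjoint, $J=w^*w$ satisfies $XJ\equiv_C[H,J]$. The same relation then holds for $J^{-1/2}$, because the power series is equivariant under conjugation.

Thus $u=wJ^{-1/2}$ is $G$-valued and satisfies $\mathcal Du\equiv_C0$. The associated change of chart fixes $C$ pointwise, and $H^u\equiv_CY$.

**Step 4. Conclusion.**

We now have $X\equiv_CY_Q$ near $o$. Apply Proposition 5.1(b) in setting (II), with the trivial group in place of $L$. It gives a smooth local diffeomorphism that fixes $o$ and carries $X$ to $Y_Q$. This proves Theorem A. ∎

### End of the proof of Theorem B

It remains to treat the nearby zeros of $X$. A zero of $Y_Q$ near $o$ is represented by a null eigenvector of $Y$ near $e_0$. Its eigenvalue must be $a$, so it lies in $V_a\cap\ker N$. Hence every such zero belongs to $\Lambda$.

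All the changes of chart in Steps 1–4 fix $\Lambda$ pointwise near $o$. So every zero of $X$ near $x_0$ has the form $\pi(b(y))$ with $y\in A$. Since $b(y)\in\mathcal F$, the curvature vanishes to infinite order there. ∎

### Proof of Corollary C

By Theorem B, $X$ is linear in some chart about $x_0$. As in [DFMPZ, §2.2], choose the metric $g'$ in the conformal class whose volume density is the coordinate density. Then $X$ has constant $g'$-divergence, so $\mathcal L_Xg'$ is a constant multiple of $g'$.

In particular, $X$ preserves the Levi-Civita connection of $g'$. It is therefore linear in $g'$-normal coordinates at each of its zeros. Its zero set is thus a totally geodesic submanifold for $g'$, and hence is totally umbilical for $g$. The last assertion follows from Theorem B(2). ∎

## References

[BMO] F. Belgun, A. Moroianu, L. Ornea, *Essential points of conformal vector fields*, J. Geom. Phys. 61 (2011).

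[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[CM] A. Čap, K. Melnick, *Essential Killing fields of parabolic geometries: projective and conformal structures*, Cent. Eur. J. Math. 11 (2013); arXiv:1211.5477.

[CS] A. Čap, J. Slovák, *Parabolic Geometries I: Background and General Theory*, Amer. Math. Soc., 2009.

[D] A. Derdzinski, *Zeros of conformal fields in any metric signature*, Class. Quantum Grav. 28 (2011); arXiv:1011.5524.

[DFMPZ] S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib, *A local Lorentzian Ferrand–Obata theorem for conformal vector fields*, arXiv:2511.03713.

[F] C. Frances, *Local dynamics of conformal vector fields*, Geom. Dedicata 158 (2012); arXiv:0909.0044.

[FM] C. Frances, K. Melnick, *Formes normales pour les champs conformes pseudo-riemanniens*, Bull. Soc. Math. France 141 (2013); arXiv:1008.3781.

[K] S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.

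[MN] K. Melnick, K. Neusser, *Strongly essential flows on irreducible parabolic geometries*, Trans. Amer. Math. Soc. 368 (2016); arXiv:1410.4647.

[N] E. Nelson, *Topics in Dynamics I: Flows*, Princeton University Press, 1969.

[W] H. Whitney, *Analytic extensions of differentiable functions defined in closed sets*, Trans. Amer. Math. Soc. 36 (1934), 63–89.
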